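\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\bfa{{\mathbf a}}\def\bfb{{\mathbf b}}\def\bfc{{\mathbf c}}
\def\bfe{{\mathbf e}}\def\bff{{\mathbf f}}\def\bfh{{\mathbf h}}
\def\bfv{{\mathbf v}}\def\bfw{{\mathbf w}}\def\bfx{{\mathbf x}}
\def\bfy{{\mathbf y}}\def\bfz{{\mathbf z}}
\def\bfalp{{\boldsymbol\alpha}}\def\bfbet{{\boldsymbol\beta}}
\def\bfgam{{\boldsymbol\gamma}}\def\bflam{{\boldsymbol\lambda}}
\def\calB{{\mathcal B}}\def\calJ{{\mathcal J}}\def\calM{{\mathcal M}}
\def\calV{{\mathcal V}}
\def\F{{\mathbb F}}\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}\def\T{{\mathbb T}}\def\E{{\mathbb E}}
\def\grS{{\mathfrak S}}\def\grM{{\mathfrak M}}
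\def\eps{\varepsilon}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title[A linear condition on the rational pencil]{Systems of forms with a linear condition on the rational pencil}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hardy--Littlewood asymptotic formula for a system of $r$ integral forms of degree $d$, provided that the singular locus of every non-trivial rational combination of the forms has codimension greater than $r\min(2d,d+6)2^{d-1}$. The theorem of Birch, as refined by Dietmann and Schindler, requires $r(r+1)(d-1)2^{d-1}$. Linear growth in $r$ is best possible, and for $d\geq 8$ our bound is at most $r$ times Birch's bound for one form.\par
We also obtain linear conditions in Schmidt's theorem on the $h$-invariant and in Skinner's theorem over number fields.
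\end{abstract}

\maketitle

\section{Introduction}

Let $\bff=(f_1,\ldots,f_r)$ be a system of forms of degree $d\geq 2$ in $\Z[x_1,\ldots,x_n]$. Fix a box $\calB\subset[-1,1]^n$ of positive volume with sides parallel to the axes, and for $P\geq 1$ put
\[
N(P)=\sharp\{\bfx\in\Z^n\cap P\calB:\ \bff(\bfx)=0\}.
\]
One calls $\bff$ a \emph{Hardy--Littlewood system} if
\begin{equation}\label{HL}
N(P)=\grS\calJ P^{n-rd}+O(P^{n-rd-\delta})
\end{equation}
for some $\delta>0$, where $\grS$ is the singular series and $\calJ$ is the singular integral. Write $f_\bfb=b_1f_1+\ldots+b_rf_r$, let $\Sing(F)$ be the affine variety on which the gradient of a form $F$ vanishes, and set
\[
u=\max_{\bfb\in\Z^r\setminus\{0\}}\dim\Sing(f_\bfb).
\]
Refining a theorem of Birch \cite{Bir}, Dietmann \cite{Die} and Schindler \cite[Theorem 1.1]{Sch} proved \eqref{HL} under the condition
\begin{equation}\label{old}
n-u>r(r+1)(d-1)2^{d-1}.
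\end{equation}

Conditions linear in $r$ have since been found under other hypotheses. Rydin Myerson treated quadratic forms for which every non-trivial \emph{real} combination has rank greater than $8r$ \cite{RM1}, smooth complete intersections of cubics with $n\geq 25r$ \cite{RM2}, and generic systems of degree $d$ with $n\geq(d2^d+1)r$ \cite{RM3}. Kim and Yeon \cite{KY} reached $n\geq 4r+1$ for smooth complete intersections of quadrics. These results do not give a linear condition in terms of $u$. For instance, when a form is descended from a totally real field of degree $r$, some real combination has a singular locus of codimension only $(n-u)/r$.

Our main result makes \eqref{old} linear in $r$, in every degree and with no further hypothesis. Put
\[
C_d=\min(2d,\,d+6)\,2^{d-1}.
\]

\begin{theorem}\label{thm1}
Suppose that
\[
n-\max_{\bfb\in\Z^r\setminus\{0\}}\dim\Sing(f_\bfb)>C_d\,r.
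\]
Then $\grS$ and $\calJ$ converge absolutely, and \eqref{HL} holds for some $\delta>0$.
\end{theorem}

As usual, absolute convergence implies that $\grS\calJ>0$ if $\bff$ has a non-singular zero in the interior of $\calB$ and over every $\Q_p$; see \cite[Sections 6 and 7]{Bir}.

The condition in Theorem \ref{thm1} is weaker than \eqref{old} for $r\geq 4$ when $d=2$, for $r\geq 3$ when $d=3$, and for all $r\geq 2$ when $d\geq 4$. A smooth complete intersection has $u\leq r-1$, and $C_d\leq d2^d$, so the theorem contains the three results of Rydin Myerson quoted above.

The order of growth in $r$ cannot be reduced. Consider the equation $\sum_{i=1}^{d-1}(x_i^d-y_i^d)=0$ over the integers of a number field of degree $r$. It is equivalent to a system of $r$ rational forms with $n=(2d-2)r$ and $u=0$. For $\calB=[-1,1]^n$ the solutions $x_i=y_i$ give $N(P)\gg P^{n-rd+r}$, so \eqref{HL} fails.

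A natural goal for the constant is $(d-1)2^d$, which is Birch's bound for a single form. Theorem \ref{thm1} attains this for $d=8$ and improves on it for $d\geq 9$, by a factor tending to $2$. For $2\leq d\leq 7$ we fall short of it, by a factor of at most $d/(d-1)$. When $r=1$ more is known: Diao and Wurzinger \cite{DW} need only $n-u\geq 2^{d+1}-3$ for a smoothly weighted count.

Since only rational combinations occur and the condition is linear in $r$, the theorem passes to number fields with no dependence on their degree. This replaces the quadratic condition of Skinner \cite{Ski}.

\begin{corollary}\label{cor1}
Let $K$ be a number field with integral basis $\omega_1,\ldots,\omega_m$, and let $F_1,\ldots,F_r\in\mathcal O_K[x_1,\ldots,x_n]$ be forms of degree $d$. Suppose that $n-\dim\Sing(F_\bfb)>C_dr$ for all $\bfb\in K^r\setminus\{0\}$. Then the $mr$ forms $\Tr_{K/\Q}(\omega_jF_i)$ in $mn$ rational variables are a Hardy--Littlewood system.
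\end{corollary}

Our second application concerns the $h$-invariant. For a rational form $F$, let $h(F)$ be the least number of products of two rational forms of positive degree with sum $F$, and put $h(\bff)=\min_{\bfb\in\Z^r\setminus\{0\}}h(f_\bfb)$. Let $\phi(d)$ be the function of Schmidt \cite{Schm}, for which $\phi(2)=\phi(3)=1$, $\phi(4)=3$ and $\phi(d)<(\log 2)^{-d}d!$. Sharpening Schmidt's theorem, Schindler \cite[Theorem 1.3]{Sch} obtained \eqref{HL} when $h(\bff)>\phi(d)r(r+1)(d-1)2^{d-1}$. We replace the factor $r+1$ by $2d$.

\begin{theorem}\label{thm2}
If $h(\bff)>\phi(d)\,d(d-1)2^d\,r$, then $\bff$ is a Hardy--Littlewood system.
\end{theorem}

The proofs start from Rydin Myerson's observation \cite{RM1} that the product of the exponential sums at $\bfalp$ and $\bfalp+\bfbet$ can be bounded in terms of $\bfbet$ alone. He applies it to all small real $\bfbet$, which brings in the real pencil. We apply it only to a grid of points $\bfbet=\bfb/v$ with $\bfb\in\Z^r$. The corresponding translates of the set of large values are then disjoint, and this bounds its measure. We choose $v$ within a cluster of integers having distinct large prime factors. Each $f_\bfb$ has good reduction at one of these primes, which is why a hypothesis over $\Q$ suffices.

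Our differencing uses the ranges of Browning and Prendiville \cite{BP}, together with the dilated shifts and factorable denominators of Diao and Wurzinger \cite{DW}. This gives the constant $d2^d$. To reach $(d+6)2^{d-1}$ we impose congruences on $\bff(\bfx)$ and gain their density in Cauchy's inequality, as in the $q$-analogue of van der Corput's method used by Heath-Brown \cite{HB} and Marmon \cite{Mar}.

Section 2 contains the geometry. In Section 3 we prove our form of Weyl's inequality and two estimates for large values, and in Section 4 we deduce the results above. Throughout, $|\cdot|$ is the maximum norm, $\|\cdot\|$ without a subscript is the distance to the nearest integer, and $\T=\R/\Z$. Implied constants may depend on $\bff$, $\calB$ and $\eps>0$, and $P$ is large in terms of these.

\section{Singular loci in a linear system}

Let $F$ be a form of degree $d$ in $N$ variables over a field. Let $\Gamma_F$ be the symmetric multilinear form obtained by differencing $F$ in $d$ directions, so that $\Gamma_F(\bfx,\ldots,\bfx)=d!F(\bfx)$. Let $\calM_F$ be the variety defined by
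\[
\Gamma_F(\bfh_1,\ldots,\bfh_{d-1},\bfe_j)=0,\qquad 1\leq j\leq N,
\]
where the $\bfe_j$ are the unit vectors. We write $\rk(F)$ for the codimension of $\Sing(F)$, which we call the rank of $F$, and $\rho(F)$ for the codimension of $\calM_F$. Dimensions are taken over an algebraic closure. For our system we put
\[
\mu=n-u=\min_{\bfb\in\Z^r\setminus\{0\}}\rk(f_\bfb),\qquad
\rho=\min_{\bfb\in\Z^r\setminus\{0\}}\rho(f_\bfb).
\]

A closed cone has codimension greater than $k$ if and only if some linear space of dimension $k+1$ meets it only at the origin. This criterion, the affine intersection theorem and elimination theory give the following standard facts.
\begin{enumerate}
\item[(R1)] A linear substitution does not increase the rank, and $\rk(F+G)\leq\rk(F)+\rk(G)$.
\item[(R2)] Each of the conditions $\rk(F)\leq k$ and $\rho(F)\leq k$ is equivalent to the vanishing of finitely many integer polynomials in the coefficients of $F$. These polynomials do not depend on the field.
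\item[(R3)] In characteristic zero, $\rho(F)\geq\rk(F)$, as one sees on the diagonal $\bfh_1=\ldots=\bfh_{d-1}$. In particular $\rho\geq\mu$.
\end{enumerate}

We call a variety \emph{bounded} if it is defined by $O(1)$ polynomials of degree $O(1)$ in $O(1)$ variables. The empty variety has infinite codimension. For a coordinate projection of a bounded variety, the closure of the set of points whose fibre has at least a given dimension is again bounded, by Chevalley's theorem applied to the universal family. We also use the elementary estimate
\begin{equation}\label{triv}
\sharp\{\bfh\in\Z^N:\ |\bfh|<H,\ \bfh\bmod p\in V\}\ll H^N\min(H,p)^{-c},
\end{equation}
valid for $H\geq 1$ and a bounded variety $V$ of codimension at least $c$ over $\overline\F_p$; see \cite[Lemma 4]{BHB}.

The three lemmas of this section are needed only for $d\geq 7$. The first says that if all rational members of a linear system have large rank, then few of its other members have small rank. For cubic forms, Dietmann and Wooley \cite{DiW} obtain related information from semistability.

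\begin{lemma}\label{lem:dim}
Let $F_1,\ldots,F_R\in\Z[y_1,\ldots,y_N]$ be forms of degree $d$, and let $M$ be a positive integer with $\rk(F_\bfb)\geq M$ for all $\bfb\in\Q^R\setminus\{0\}$. Then, for every $k\geq 0$, the variety $Z_k=\{\bfb\in\overline\Q^R:\rk(F_\bfb)\leq k\}$ satisfies
\[
\dim Z_k\leq 2(d-1)kR/M.
\]
\end{lemma}

\begin{proof}
We may assume that $s=\dim Z_k\geq 1$. Let $\bfz$ be a smooth point of the reduced variety $Z_k$ on a component of dimension $s$, and let $W$ be the tangent space there. By (R1), the translate $Z_k-\bfz$ lies in the closed cone $Z_{2k}$. A homogeneous polynomial vanishing on $Z_k-\bfz$ vanishes on its tangent cone at the origin. Hence $W\subset Z_{2k}$.

Let $W$ be defined over a number field $K=\Q(\vartheta)$ of degree $m$. For $\bfw\in W\cap K^R$ put $\bfb_j=\Tr_{K/\Q}(\vartheta^j\bfw)\in\Q^R$. Since $W\cap K^R$ has dimension $ms$ over $\Q$, we can choose $\bfw\neq 0$ with $\bfb_j=0$ for $0\leq j<\lceil ms/R\rceil-1$. The trace form is non-degenerate, so there is a least $l\geq 0$ with $\bfb_l\neq 0$, and $l+1\geq ms/R$.

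Put $\bfy(\zeta)=\bfy_0+\bfy_1\zeta+\ldots+\bfy_l\zeta^l$, and let $[\zeta^j]$ denote the coefficient of $\zeta^j$. Summing over the embeddings $\sigma$ of $K$ gives
\[
\sum_\sigma F_{\sigma\bfw}\bigl(\bfy(t\sigma\vartheta)\bigr)=\sum_{j\geq l}t^j\,[\zeta^j]F_{\bfb_j}(\bfy(\zeta)).
\]
Each $\sigma\bfw$ lies in $Z_{2k}$. Thus for every $t$ the left side is a form in $\bfy_0,\ldots,\bfy_l$ of rank at most $2km$. We divide by $t^l$ and let $t\to 0$. By (R2), the form $G=[\zeta^l]F_{\bfb_l}(\bfy(\zeta))$ has rank at most $2km$.

The singular locus of $G$ is given by $\nabla F_{\bfb_l}(\bfy(\zeta))\equiv 0\bmod\zeta^{l+1}$. Choose a linear space $U$ of dimension $M$ meeting $\Sing(F_{\bfb_l})$ only at the origin. Suppose that $\bfy(\zeta)\neq 0$ has coefficients in $U$ and degree at most $l/(d-1)$. If its lowest term is $\bfy_i\zeta^i$, then $\nabla F_{\bfb_l}(\bfy(\zeta))$ has a non-zero term of degree $(d-1)i\leq l$. So $\bfy(\zeta)$ is not a singular point of $G$. It follows that
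\[
2km\geq\rk(G)\geq M\Bigl(\Bigl\lfloor\frac l{d-1}\Bigr\rfloor+1\Bigr)\geq\frac{M(l+1)}{d-1}\geq\frac{Mms}{(d-1)R}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:ci}
In Lemma \ref{lem:dim}, suppose that $M\geq 4(d-1)R$. Then for all large primes $p$ the variety $F_1=\ldots=F_R=0$ has codimension $R$ over $\overline\F_p$.
\end{lemma}

\begin{proof}
For large $p$, a form $F$ over $\F_p$ of rank $k$ satisfies
\[
\sum_{\bfy\in\F_p^N}e(F(\bfy)/p)\ll p^{N-k/2}.
\]
This is Deligne's estimate \cite[Th\'eor\`eme 8.4]{Del}, applied on the cosets of a $k$-dimensional subspace on which $F$ is non-singular; compare \cite[Lemma 7]{BHB}. By (R2), there are $O(p^{\dim Z_k})$ vectors $\bfb\in\F_p^R$ with $\rk(F_\bfb)=k$. Lemma \ref{lem:dim} gives $\dim Z_k\leq k/2$. By orthogonality, the number of common zeros in $\F_p^N$ is therefore
\[
\ll p^{N-R}\sum_{k=0}^Np^{\dim Z_k-k/2}\ll p^{N-R}.
\]
Now apply the Lang--Weil estimate at primes which split completely in a field of definition of the components. This shows that the variety has dimension at most $N-R$ over $\overline\Q$, and hence exactly $N-R$. The same then holds over $\overline\F_p$ for all large $p$.
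\end{proof}

We apply this to the systems produced by differencing. For a prime $p$ and $a\geq 1$, let $D_{a,p}(\bfh_0,\ldots,\bfh_{a-1})$ be the proportion of $\bfx\in\F_p^n$ for which
\begin{equation}\label{cube}
\bff\Bigl(\bfx+\sum_{i\in I}\bfh_i\Bigr)=0\quad\text{for all }I\subset\{0,\ldots,a-1\}.
\end{equation}

\begin{lemma}\label{lem:cube}
Suppose that $\mu\geq(d-1)2^{d-1}r$ and $1\leq a\leq d-3$. For every large prime $p$ there are bounded varieties $V_s$ in the variables $\bfh_0,\ldots,\bfh_{a-1}$, of codimension at least $2^{d-3-a}s$, such that
\[
D_{a,p}\ll\sum_{s=0}^{2^ar}p^{s-2^ar}\,\mathbf 1_{V_s}.
\]
\end{lemma}

\begin{proof}
Put $J=2^{d-3-a}$. Consider the equations \eqref{cube} for $J$ independent vectors $\bfx_1,\ldots,\bfx_J$ and common $\bfh_0,\ldots,\bfh_{a-1}$. These are $R=2^{d-3}r$ forms of degree $d$ in $(J+a)n$ variables. We claim that every non-trivial rational combination $F$ of them has rank at least $\mu$.

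Let $\Delta_I$ be the iterated forward difference in the directions $\bfh_i$ with $i\in I$. Since $\bff(\bfx+\sum_{i\in I}\bfh_i)=\sum_{I'\subset I}\Delta_{I'}\bff(\bfx)$, an invertible change of coefficients gives
\[
F=\sum_{j=1}^J\sum_I\Delta_If_{\bfc_{j,I}}(\bfx_j),
\]
with $\bfc_{j,I}\in\Q^r$ not all zero. Choose $I$ minimal such that some $\bfc_{j,I}$ is non-zero, say $\bfc_{1,I}\neq 0$. Put $\bfh_i=0$ for $i\notin I$, so that only the terms belonging to $I$ remain. Replace $\bfh_i$ by $t\bfh_i$ for $i\in I$, divide by $t^{|I|}$ and let $t\to 0$. By (R1) and (R2), the resulting form
\[
G=\sum_{j=1}^J\Bigl(\prod_{i\in I}\bfh_i\cdot\nabla\Bigr)f_{\bfc_{j,I}}(\bfx_j)
\]
has rank at most $\rk(F)$. If all the vector variables are put equal to $\bfy$, then the gradient of $G$ in $\bfx_1$ is a non-zero constant times $\nabla f_{\bfc_{1,I}}(\bfy)$. Hence $\rk(G)\geq\mu$, which proves the claim.

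As $\mu\geq 4(d-1)R$, Lemma \ref{lem:ci} shows that our $R$ forms define a variety $Y$ of codimension $R$ over $\overline\F_p$. Let $X_\bfh$ be the variety of solutions $\bfx$ to \eqref{cube}, and let $V_s$ be the closure of the set of $\bfh$ with $\operatorname{codim}X_\bfh\leq 2^ar-s$, for $s\geq 1$. Let $V_0$ be the whole space. The fibre of $Y$ over $\bfh$ is $X_\bfh^J$, so
\[
\operatorname{codim}V_s+J(2^ar-s)\geq R=2^aJr.
\]
Thus $\operatorname{codim}V_s\geq Js$. The lemma follows on applying \eqref{triv} to $X_\bfh$.
\end{proof}

\section{A variant of Weyl's inequality for two exponential sums}

For $\bfalp\in\T^r$ and a positive integer $q$, put
\[
S_q(\bfalp)=\sum_{\substack{\bfx\in\Z^n\cap P\calB\\ \bff(\bfx)\equiv 0\bmod q}}e(\bfalp\cdot\bff(\bfx)),\qquad S(\bfalp)=S_1(\bfalp).
\]
In this section we assume $\rho>0$ and use the following parameters. Let $0\leq k\leq d-1$, let $p_1,\ldots,p_k$ be distinct primes, and put $p_a=1$ for $k<a\leq d-1$. Let $H_1,\ldots,H_{d-1}\geq 1$ satisfy $p_aH_a\leq P$. We write
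\[
q=p_1\cdots p_k,\qquad Q=H_1\cdots H_{d-1},\qquad H_0=4P.
\]
Positive integers $m_1,\ldots,m_{d-1}$ are called \emph{admissible} if $p_a\mid m_a$ and $m_aH_a\leq P$ for all $a$. All estimates are uniform in these parameters.

For $0\leq a\leq d-1$, let $\bfh_a$ range over the integer vectors with $|\bfh_a|<H_a$, equipped with the uniform probability measure. Given a function $G(\bfh_0,\ldots,\bfh_{d-1})$ and $\bflam=(\lambda_0,\ldots,\lambda_{d-1})\in[0,1]^d$, we define the mixed norm $\|G\|_\bflam$ as follows. First take the $L^{1/\lambda_{d-1}}$ norm in $\bfh_{d-1}$, then the $L^{1/\lambda_{d-2}}$ norm in $\bfh_{d-2}$, and so on down to $\bfh_0$. The value $\lambda_a=0$ stands for the supremum. This norm is non-increasing in each $\lambda_a$, and H\"older's inequality gives
\begin{equation}\label{holder}
\|GG'\|_{\bflam+\bflam'}\leq\|G\|_\bflam\|G'\|_{\bflam'}.
\end{equation}
We write $\|G\|_*$ for the norm with $\lambda_a=2^{-a}$ for all $a$.

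\begin{lemma}\label{lem:mixed}
Let $p$ be prime, and let $V$ be a bounded variety over $\overline\F_p$, of codimension at least $c$, in the variables $\bfh_a$ with $a\in I$. If $Y\geq 1$ satisfies $Y\leq\min(H_a,p)^{\lambda_a}$ for all $a\in I$, then $\|\mathbf 1_V\|_\bflam\ll Y^{-c}$.
\end{lemma}

\begin{proof}
We may take $c$ to be an integer. We use induction on $|I|$, the case $I=\emptyset$ being trivial. Let $a=\min I$. For $1\leq j\leq c$, the $\bfh_a$ whose fibre has codimension $c-j$ lie on a bounded variety of codimension at least $j$. By \eqref{triv}, they have probability $O(\min(H_a,p)^{-j})$. By induction, the norm of such a fibre is $O(Y^{j-c})$. All other fibres have norm $O(Y^{-c})$. Hence
\[
\|\mathbf 1_V\|_\bflam\ll\sum_{j=0}^c\min(H_a,p)^{-j\lambda_a}Y^{j-c}\ll Y^{-c}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:weyl}
Let $m_1,\ldots,m_{d-1}$ be admissible and let $\bfbet\in\R^r$. Let $\chi$ be the indicator function of the conditions
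\[
\bigl\|m_1\cdots m_{d-1}\Gamma_{f_\bfbet}(\bfh_1,\ldots,\bfh_{d-1},\bfe_j)\bigr\|\leq P^{\eps-1},\qquad 1\leq j\leq n,
\]
and put $D_a=D_{a,p_a}(\bfh_0,m_1\bfh_1,\ldots,m_{a-1}\bfh_{a-1})$ for $1\leq a\leq k$. Then, for all $\bfalp$ and every $A>0$,
\[
|S_q(\bfalp)S_q(\bfalp+\bfbet)|\ll_A(P\log P)^{2n}\Bigl\|\chi\prod_{a=1}^kD_a^{2^{-a}}\Bigr\|_*+P^{-A}.
\]
\end{lemma}

\begin{proof}
Fix a smooth function $w$ supported in $(-2,2)^n$ and equal to $1$ on $\calB$. The Fourier transform of the indicator function of $\Z^n\cap P\calB$ has $L^1(\T^n)$ norm $O((\log P)^n)$. Hence $S_q(\bfalp)\ll(\log P)^n|\sum_\bfx G(\bfx)|$, where
\[
G(\bfx)=w(\bfx/P)\,\mathbf 1_{\bff(\bfx)\equiv 0\bmod q}\;e(\bfalp\cdot\bff(\bfx)+\bfgam\cdot\bfx)
\]
for a suitable $\bfgam\in\R^n$. Define $G'$ in the same way for $\bfalp+\bfbet$, and put $G_0(\bfx)=G'(\bfx+\bfh_0)\overline{G(\bfx)}$. The phase of $G_0$ is $f_\bfbet(\bfx)$ plus a polynomial of degree less than $d$.

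We define $G_1,\ldots,G_{d-1}$ successively. For $a\leq k$, the congruences modulo $p_a$ occurring in $G_{a-1}$ are exactly those counted by $D_a$. Let $\nu_a$ be their indicator function, and let $G_{a-1}^\flat$ be the product of the other factors of $G_{a-1}$. For $a>k$ put $\nu_a=D_a=1$ and $G^\flat_{a-1}=G_{a-1}$. Then set
\[
G_a(\bfx)=G^\flat_{a-1}(\bfx+m_a\bfh_a)\overline{G^\flat_{a-1}(\bfx)}.
\]
Write $\Sigma_a=P^{-n}|\sum_\bfx G_a(\bfx)|$ for $0\leq a\leq d-1$, so that
\[
|S_q(\bfalp)S_q(\bfalp+\bfbet)|\ll(P\log P)^{2n}\,\E_{\bfh_0}\Sigma_0.
\]

The function $\nu_a$ is periodic modulo $m_a$. Averaging over $\bfv\in\Z^n\cap[0,H_a)^n$, we get
\[
\sum_\bfx G_{a-1}(\bfx)=\sum_\bfx\nu_a(\bfx)\,\E_\bfv G^\flat_{a-1}(\bfx+m_a\bfv).
\]
Only $|\bfx|\ll P$ contribute, and the sum of $\nu_a$ over this range is $O(P^nD_a)$ because $p_a\leq P$. Cauchy's inequality therefore gives $\Sigma_{a-1}^2\ll D_a\,\E_{\bfh_a}\Sigma_a$. On iterating, we obtain
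\[
\E_{\bfh_0}\Sigma_0\ll\Bigl\|\Sigma_{d-1}^{2^{1-d}}\prod_{a=1}^kD_a^{2^{-a}}\Bigr\|_*.
\]

No congruences remain in $G_{d-1}$. Its weight is a smooth function of $\bfx/P$ with bounded support and bounded derivatives. Its phase is linear, and the coefficient of $x_j$ is $m_1\cdots m_{d-1}\Gamma_{f_\bfbet}(\bfh_1,\ldots,\bfh_{d-1},\bfe_j)$. Poisson summation gives $\Sigma_{d-1}\ll_A\chi+P^{-A}$ for every $A$, and the lemma follows.
\end{proof}

The next lemma supplies a large grid of vectors $\bfbet$ for which $\chi$ has small support.

\begin{lemma}\label{lem:grid}
Let $0<\eps<1/4$ and put $B=P^{d-4\eps}q^{-1}Q^{-2}$. There is a positive integer $v_0$ with the following property. For each $\bfb\in\Z^r$ with $0<|\bfb|\leq B$, there are admissible $m_1,\ldots,m_{d-1}$ and a prime $\ell\geq P^{1-3\eps}$ such that the function $\chi$ attached to $\bfbet=\bfb/(qv_0)$ is supported on a bounded variety over $\overline\F_\ell$ of codimension at least $\rho$ in the variables $\bfh_1,\ldots,\bfh_{d-1}$.
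\end{lemma}

\begin{proof}
Put $L=P^{1-2\eps}$, $M_a=P/(p_aH_a)\geq 1$ and
\[
X=LM_1\cdots M_{d-1}=P^{2\eps}BQ.
\]
Consider the products $v=\ell t_1\cdots t_{d-1}$, where $\ell\in(L/2,L]$ is prime and the $t_a\in(M_a/2,M_a]$ are integers. They lie in $(2^{-d}X,X]$. There are $\gg X/\log P$ choices of the factors, and so $\gg XP^{-\eps/2}$ distinct products, by the divisor bound. Some interval of length $P^\eps$ therefore contains a set $\calV$ of $\gg P^{\eps/2}$ such products. Fix a factorisation of each. Different members of $\calV$ have different primes $\ell$, since $L/2>P^\eps$. Let $v_0$ be any member of $\calV$.

Let $0<|\bfb|\leq B$. By (R2), there is a non-zero integer $\Delta$, of size $P^{O(1)}$, such that $\calM_{f_\bfb}$ has codimension at least $\rho$ modulo every prime not dividing $\Delta$. As $\Delta$ has $O(\log P)$ prime factors, some $v=\ell t_1\cdots t_{d-1}\in\calV$ has $\ell\nmid\Delta$. The integers $m_a=p_at_a$ are admissible, and their product is $qv/\ell$.

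Write $z_j=\Gamma_{f_\bfb}(\bfh_1,\ldots,\bfh_{d-1},\bfe_j)$. This is an integer of size $O(BQ)$, and hence
\[
m_1\cdots m_{d-1}\Gamma_{f_\bfbet}(\bfh_1,\ldots,\bfh_{d-1},\bfe_j)
=\frac v{v_0}\cdot\frac{z_j}\ell
=\frac{z_j}\ell+O\Bigl(\frac{P^\eps BQ}{X\ell}\Bigr).
\]
The error term is $O(P^{-\eps}/\ell)$. If $\ell\nmid z_j$, then this number has distance at least $1/(2\ell)>P^{\eps-1}$ from $\Z$. So $\chi$ is supported on the reduction of $\calM_{f_\bfb}$ modulo $\ell$.
\end{proof}

We use Lemma \ref{lem:grid} through the following remark. Suppose that $\Xi>0$ satisfies $|S_q(\bfalp)S_q(\bfalp+\bfbet)|\leq\Xi^2$ for all $\bfalp$ and all the vectors $\bfbet$ of the lemma. Then the translates of $\{\bfalp:|S_q(\bfalp)|>\Xi\}$ by $\bfb/(qv_0)$, for $\bfb\in\Z^r\cap[0,B]^r$, are pairwise disjoint. There are at least $B^r$ of them, so
\begin{equation}\label{pack}
\meas\{\bfalp\in\T^r:|S_q(\bfalp)|>\Xi\}\leq\bigl(qQ^2P^{-d+4\eps}\bigr)^r.
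\end{equation}

\begin{proposition}\label{prop:large}
Let $\eps>0$. Uniformly for $P^{-\rho/2^d}\leq\tau\leq 1$, we have
\[
\meas\{\bfalp\in\T^r:|S(\bfalp)|>\tau P^{n+\eps}\}\leq P^{-rd+\eps}\,\tau^{-(2^{d+2}-8)r/\rho}.
\]
\end{proposition}

\begin{proof}
Take $k=0$, $T=\tau^{-2/\rho}$ and $H_a=T^{2^a}$ for $1\leq a\leq d-1$. Then $1\leq H_a\leq P$ and $Q=T^{2^d-2}$. In Lemma \ref{lem:grid} we have $\min(H_a,\ell)\geq H_a^{1-3\eps}$ for $a\geq 1$. Lemma \ref{lem:mixed}, with $Y=T^{1-3\eps}$, now gives $\|\chi\|_*\ll\tau^2P^{O(\eps)}$. By Lemma \ref{lem:weyl}, we may take $\Xi=\tau P^{n+O(\eps)}$ in \eqref{pack}. The result follows on redefining $\eps$.
\end{proof}

\begin{proposition}\label{prop:cong}
Suppose that $d\geq 7$ and $\mu\geq(d-1)2^{d-1}r$, and let $\eps>0$. There are distinct primes $p_1,\ldots,p_{d-5}\leq P$ whose partial products $q_k=p_1\cdots p_k$ satisfy $q_{d-5}\geq P^{d-6}$ and
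\[
\meas\bigl\{\bfalp\in\T^r:|S_{q_k}(\bfalp)|>q_k^{-r/2}P^{n-\mu/2^d+\eps}\bigr\}\leq q_k^rP^{(5-d)r+\eps}
\]
for $1\leq k\leq d-5$.
\end{proposition}

\begin{proof}
Write $x_+=\max(x,0)$. Put $\theta_0=1$, and for $1\leq a\leq d-1$ put
\[
\theta_a=2^{a+1-d}\bigl(1+4(d-5-a)_+\bigr),\qquad H_a=P^{\theta_a}.
\]
Then every $\theta_a\leq 1$, and
\[
\sum_{a=1}^{d-5}\theta_a<\frac1{16}\sum_{i\geq 0}\frac{1+4i}{2^i}=\frac58,\qquad
\sum_{a=d-4}^{d-1}\theta_a=\frac{15}8.
\]
In particular $Q^2\leq P^5$. Choose distinct primes $p_a\in(\frac12P^{1-\theta_a},P^{1-\theta_a}]$ for $1\leq a\leq d-5$. Their product exceeds $P^{d-6}$.

Fix $k$, and apply Lemmas \ref{lem:weyl} and \ref{lem:grid} with the first $k$ of these primes. We estimate the factors $\chi$ and $D_a^{2^{-a}}$ in separate norms. Define $\bflam^{(0)}$ by $\lambda^{(0)}_0=0$ and $\lambda^{(0)}_i=2^{1-d}/\theta_i$ for $i\geq 1$. Lemma \ref{lem:mixed}, with $Y=P^{(1-3\eps)2^{1-d}}$, and (R3) give
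\[
\|\chi\|_{\bflam^{(0)}}\ll P^{-\mu/2^{d-1}+O(\eps)}.
\]

For $1\leq a\leq k$, define $\bflam^{(a)}$ by $\lambda^{(a)}_i=2^{3-d}/\theta_i$ for $0\leq i<a$, and $\lambda_i^{(a)}=0$ otherwise. For $1\leq i\leq k$, admissibility forces $m_i=p_i$, because $2p_iH_i>P$. Thus $m_1,\ldots,m_{a-1}$ are invertible modulo $p_a$, and the conclusion of Lemma \ref{lem:cube} holds for $D_a$ after a linear change of variables. Since $\min(H_i,p_a)\geq p_a^{\theta_i}$, we may apply Lemma \ref{lem:mixed} to the varieties $V_s$ with $Y=p_a^{2^{3-d}}$. This gives
\[
\bigl\|D_a^{2^{-a}}\bigr\|_{\bflam^{(a)}}\ll\sum_{s=0}^{2^ar}p_a^{s/2^a-r}\,Y^{-2^{d-3-a}s}\ll p_a^{-r}.
\]

The exponents satisfy $\sum_{a=0}^k\lambda_0^{(a)}=k2^{3-d}\leq 1$, and for $i\geq 1$ we have
\[
\sum_{a=0}^k\lambda_i^{(a)}=\frac{2^{1-d}(1+4(k-i)_+)}{\theta_i}\leq 2^{-i}.
\]
Hence \eqref{holder} yields
\[
\Bigl\|\chi\prod_{a=1}^kD_a^{2^{-a}}\Bigr\|_*\ll q_k^{-r}P^{-\mu/2^{d-1}+O(\eps)}.
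\]
We may therefore take $\Xi=q_k^{-r/2}P^{n-\mu/2^d+O(\eps)}$ in \eqref{pack}. Redefining $\eps$ completes the proof.
\end{proof}

\section{Applications}

For $\bfa\in(\Z/q\Z)^r$ and $\bfgam\in\R^r$, write
\[
S_{\bfa,q}=q^{-n}\sum_{\bfx\bmod q}e(\bfa\cdot\bff(\bfx)/q),\qquad
I(\bfgam)=\int_\calB e(\bfgam\cdot\bff(\bfx))\,d\bfx.
\]
Then $\grS=\sum_q\sum^*_\bfa S_{\bfa,q}$ and $\calJ=\int_{\R^r}I(\bfgam)\,d\bfgam$, where the star means that $\gcd(q,a_1,\ldots,a_r)=1$. Let $\grM(W)\subset\T^r$ be the union of the boxes $|\bfalp-\bfa/q|\leq WP^{-d}$ with $q\leq W$. From now on we put $W=P^{1/(2r+4)}$ and $\grM=\grM(W)$. The boxes with distinct centres in $\grM(2W)$ are disjoint, and
\begin{equation}\label{measM}
\meas\grM(2W)\ll W^{2r+1}P^{-rd}\leq P^{1-rd}.
\end{equation}

\begin{lemma}\label{lem:circle}
Suppose that $\rho>(2^{d+2}-8)r$. Then $\grS$ and $\calJ$ converge absolutely. Moreover, there is $\delta>0$ such that, for every measurable set $E$ with $\grM\subset E\subset\T^r$ and every $\eps>0$,
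\[
\int_ES(\bfalp)\,d\bfalp=\grS\calJ P^{n-rd}+O\bigl(P^{n-rd-\delta}+\meas(E)P^{n-\rho/2^d+\eps}\bigr).
\]
\end{lemma}

\begin{proof}
Fix $0<\theta\leq 1$. By \cite[Lemma 2.2]{Sch}, in which one may use $\rho$ as a lower bound for $\tilde g$, either $S(\bfalp)\ll P^{n-2^{1-d}\rho\theta+\eps}$, or there are integers $a_i$ and $1\leq q\ll P^{r(d-1)\theta}$ with $|q\alpha_i-a_i|\ll P^{-d+r(d-1)\theta}$ for all $i$. Taking $\theta$ small, we find $c>0$ such that $|S(\bfalp)|\leq P^{n-c}$ outside $\grM$.

Put $\kappa=(2^{d+2}-8)r/\rho<1$. For $P^{-\rho/2^d}\leq\tau\leq P^{-c}$, Proposition \ref{prop:large} shows that the integral of $|S|$ over the set where $\tau<P^{-n-\eps}|S|\leq 2\tau$ is $O(\tau^{1-\kappa}P^{n-rd+2\eps})$. We may assume that $\eps$ is small. Summing dyadically, we obtain $\delta_1\in(0,1/2)$ such that
\begin{equation}\label{minor}
\int_{E\setminus\grM}|S(\bfalp)|\,d\bfalp\ll P^{n-rd-\delta_1}+\meas(E)P^{n-\rho/2^d+\eps}.
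\end{equation}

For $q\leq 2W$ and $|\bfgam|\leq 2W$, splitting into residue classes gives the usual approximation
\[
S(\bfa/q+P^{-d}\bfgam)=P^nS_{\bfa,q}I(\bfgam)+O(W^2P^{n-1});
\]
see \cite[Lemma 5.1]{Bir}. By \eqref{measM}, the integral of the error term over $\grM(2W)$ is $O(W^{-1}P^{n-rd})$.

As in \cite{DW}, we deduce convergence from the minor arc estimate. Put
\[
A(W)=\sum_{q\leq W}\sideset{}{^*}\sum_\bfa|S_{\bfa,q}|\cdot\int_{|\bfgam|\leq W}|I(\bfgam)|\,d\bfgam.
\]
Since $\rho/2^d>2$, the estimates \eqref{measM} and \eqref{minor} give
\[
A(2W)-A(W)=P^{rd-n}\int_{\grM(2W)\setminus\grM}|S(\bfalp)|\,d\bfalp+O(W^{-1})\ll W^{-\delta_1}.
\]
This holds for every large $W$, as $P$ is arbitrary. So $A(W)$ has a finite limit, which it approaches with error $O(W^{-\delta_1})$. Both factors of $A(W)$ are positive and non-decreasing. Hence $\grS$ and $\calJ$ converge absolutely, and truncating both at $W$ changes their product by $O(W^{-\delta_1})$. Thus
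\[
\int_\grM S(\bfalp)\,d\bfalp=\bigl(\grS\calJ+O(W^{-\delta_1})\bigr)P^{n-rd}.
\]
Together with \eqref{minor}, this proves the lemma.
\end{proof}

Note that $2^{d+2}-8\leq C_d\leq d2^d$ for every $d\geq 2$. Since $N(P)=\int_{\T^r}S(\bfalp)\,d\bfalp$, the choice $E=\T^r$ gives the following.

\begin{corollary}\label{cor:rho}
If $\rho>d2^dr$, then $\grS$ and $\calJ$ converge absolutely and \eqref{HL} holds.
\end{corollary}

\begin{proof}[Proof of Theorem \ref{thm1}]
For $d\leq 6$ the theorem follows from Corollary \ref{cor:rho} and (R3). Suppose that $d\geq 7$, so that
\begin{equation}\label{hyp}
\rho/2^d\geq\mu/2^d>(d/2+3)r.
\end{equation}
Take $q_1,\ldots,q_{d-5}$ from Proposition \ref{prop:cong}, and put $q_0=1$. For $1\leq k\leq d-5$, let $L_k$ be the union of the set of large values of $S_{q_k}$ in that proposition and the set $\grM+q_k^{-1}\Z^r$. Then $L_k$ is invariant under translation by $q_k^{-1}\Z^r$. By the proposition and \eqref{measM}, its measure is $O(q_k^rP^{(5-d)r+\eps})$. Put $E_k=L_k\cap\ldots\cap L_{d-5}$ and $E_{d-4}=\T^r$, so that
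\[
\grM\subset E_1\subset E_2\subset\ldots\subset E_{d-4}=\T^r.
\]

We claim that
\begin{equation}\label{chain}
q_k^{-r/2}\meas(E_{k+1})\ll P^{(3-d/2)r+\eps},\qquad 0\leq k\leq d-5.
\end{equation}
For $k=d-5$ this follows from $q_{d-5}\geq P^{d-6}$. For $k\leq d-6$ it follows from $E_{k+1}\subset L_{k+1}$ and $q_{k+1}q_k^{-1/2}\leq P^{1+k/2}\leq P^{d/2-2}$.

Let $1\leq k\leq d-5$. The set $E_{k+1}\setminus E_k$ is invariant under $q_k^{-1}\Z^r$ and is disjoint from $L_k$. Also $S_{q_k}(\bfalp)$ is the average of $S(\bfalp+\bfc/q_k)$ over $\bfc\bmod q_k$. Hence, by \eqref{chain},
\[
\int_{E_{k+1}\setminus E_k}S(\bfalp)\,d\bfalp=\int_{E_{k+1}\setminus E_k}S_{q_k}(\bfalp)\,d\bfalp\ll P^{n-\mu/2^d+(3-d/2)r+2\eps}.
\]
On $E_1$ we use Lemma \ref{lem:circle} and the case $k=0$ of \eqref{chain}. Adding the contributions gives
\[
N(P)=\grS\calJ P^{n-rd}+O\bigl(P^{n-rd-\delta}+P^{n-\mu/2^d+(3-d/2)r+2\eps}\bigr).
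\]
By \eqref{hyp}, the last exponent is less than $n-rd$ when $\eps$ is small.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
A non-trivial rational combination of the $mr$ forms equals $\Tr_{K/\Q}(F_\bfb)$ for some $\bfb\in K^r\setminus\{0\}$. After an invertible linear substitution over $\overline\Q$, this becomes the sum of the $m$ conjugates of $F_\bfb$ in disjoint sets of variables. Its rank is therefore $m\rk(F_\bfb)>C_d\,mr$, and Theorem \ref{thm1} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $F$ be an integral form of degree $d$ in $n$ variables. Schmidt's invariant $g(F)$ is the largest real number such that $\calM_F$ has $O(H^{(d-1)n-g(F)+\eps})$ integer points of height at most $H$, for every $\eps>0$. Schmidt \cite[(17.2)]{Schm} proved that $h(F)\leq\phi(d)g(F)$. By Corollary \ref{cor:rho}, it is enough to show that
\begin{equation}\label{grho}
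g(F)\leq(d-1)\rho(F).
\end{equation}
A comparison of this kind underlies the work of Baily and Lampert \cite{BL}. We include the short argument.

By the Lang--Weil estimate, there are infinitely many primes $p$ for which $\calM_F$ contains a proportion $\gg p^{-\rho(F)}$ of the points of $\F_p^{(d-1)n}$. Let $H$ be a positive integer. By the pigeonhole principle, a subgroup of index $t$ in $\Z^n$ contains at least $H^n/t$ vectors with $|\bfh|<H$. The equations of $\calM_F$ are linear in each $\bfh_a$, so we may apply this to $\bfh_1,\ldots,\bfh_{d-1}$ in turn. We obtain $\gg H^{(d-1)n}p^{-\rho(F)}$ integer points of height less than $H$ which satisfy these equations modulo $p$.

Take $H=\lfloor cp^{1/(d-1)}\rfloor$, with $c>0$ small in terms of $F$. The congruences are then equalities, so $\calM_F$ has $\gg H^{(d-1)(n-\rho(F))}$ integer points of height less than $H$. This proves \eqref{grho}.
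\end{proof}

\end{document}
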